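# The adaptive complexity of monotone submodular maximization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a constant factor, the number of rounds of parallel value queries needed for a $(1-1/e-\varepsilon)$-approximation of a monotone submodular function under a cardinality constraint $k$. For all $n^{-1/40}\le\varepsilon\le 1/2$, it is
$$\Theta\!\left(\frac{1}{\sqrt\varepsilon}\cdot\frac{\log n}{\log\log n}\right).$$
This improves both the known upper bound and the known lower bound. The algorithm makes $\tilde O(n/\varepsilon^2)$ queries. It also attains the ratio $1-1/e$, with no loss, in $\tilde O(\sqrt k)$ rounds.

## 1. Introduction

Let $f:2^E\to\mathbb R_{\ge0}$ be monotone and submodular, with $|E|=n$, and let $\mathrm{OPT}=\max\{f(S):|S|\le k\}$. The greedy algorithm has ratio $1-(1-1/k)^k>1-1/e$ [NWF78], but it takes $k$ sequential steps. In the adaptive model of Balkanski and Singer [BS18], an algorithm works in rounds. In each round it makes polynomially many value queries, which may depend only on the answers from earlier rounds. The basic question is how many rounds are needed to come within $\varepsilon$ of $1-1/e$.

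### Previous results

To our knowledge, the best previous bounds were the following.

* **Upper bound.** $O(\varepsilon^{-2}\log n)$ rounds suffice. This is due to Balkanski, Rubinstein and Singer [BRS19a], Ene and Nguyen [EN19], Fahrbach, Mirrokni and Zadimoghaddam [FMZ19], and Chekuri and Quanrud [CQ19]. Chen, Dey and Kuhnle [CDK21] obtain $O(\varepsilon^{-2}\log(n/\varepsilon))$ rounds with $O(n/\varepsilon^2)$ expected queries.
* **Lower bound for constant ratios.** Achieving any constant ratio with constant probability requires $\Omega(\log n/\log\log n)$ rounds [BS18].
* **Lower bound near $1-1/e$.** Li, Liu and Vondrák [LLV20] prove $\Omega(1/\varepsilon)$ for $\varepsilon\gtrsim1/\log n$. For smaller $\varepsilon$, down to an inverse polynomial, they prove $\Omega(\varepsilon^{-1/3}\log^{2/3}n)$.

Thus the exponent of $1/\varepsilon$ was only known to lie between $1/3$ and $2$, and a gap remained even for constant $\varepsilon$.

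### New results

**Theorem 1 (algorithm).** For every $\varepsilon\in(0,1/2]$ there is a randomized algorithm that uses $O\big(\frac{\log n}{\sqrt\varepsilon\,\log\log n}\big)$ rounds and $O(n\varepsilon^{-2}\log^4n)$ queries. With probability at least $1-1/n$, it returns a set $S$ with $|S|\le k$ and
$$f(S)\ge\big(1-(1-1/k)^k-\varepsilon\big)\mathrm{OPT}.$$

**Theorem 2 (lower bound).** There is a constant $c>0$ with the following property. For all large $n$ and all $n^{-1/40}\le\varepsilon\le1/40000$, there is a distribution over instances on $n$ elements such that any randomized algorithm using at most $\frac{c\log n}{\sqrt\varepsilon\,\log\log n}$ rounds and at most $\exp(n^{1/21})$ queries returns a set of value at most $(1-1/e-2\varepsilon)\mathrm{OPT}$, except with probability $\exp(-n^{1/21})$.

The bound of [BS18] covers $1/40000<\varepsilon\le1/2$, so we obtain the exact order.

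**Corollary 3.** Uniformly for $n^{-1/40}\le\varepsilon\le1/2$, the adaptive complexity of $(1-1/e-\varepsilon)$-approximation is $\Theta\big(\frac{\log n}{\sqrt\varepsilon\,\log\log n}\big)$.

In particular, constant ratios are achievable in $o(\log n)$ rounds. Also $(1-1/k)^k\le e^{-1-1/(2k)}\le 1/e-1/(9k)$, so taking $\varepsilon=1/(9k)$ gives the following.

**Corollary 4.** The ratio $1-1/e$ itself is achievable, with high probability, in $O(\sqrt k\,\log n/\log\log n)$ rounds.

### Ideas and their sources

The algorithm keeps a distribution $z$ on $E$. As in adaptive sequencing [BRS19b], it draws a random sequence and computes the marginal value of each element with respect to its predecessors. The sequence has length about $\sqrt\varepsilon\,k$. There are two possibilities.

* Some subsequence nearly keeps pace with the greedy guarantee. We add it to the solution.
* No subsequence does. Then the marginals are approximately weakly majorized by the greedy benchmark. This bounds their exponential moment, so a multiplicative weights update [AHK12] moves $z$ towards the optimum.

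Once the marginals are capped at $O(\sqrt\varepsilon)$ above the benchmark, a shortfall of $\varepsilon$ yields progress of about $\sqrt\varepsilon$ in relative entropy. Each outcome can therefore occur only $\tilde O(1/\sqrt\varepsilon)$ times. The cap comes from a separate reweighting procedure in the style of Clarkson [Cla95].

The lower bound uses hidden layers [BS18] and penalties that vanish on nearly symmetric sets [LLV20]. We connect $m$ layered gadgets in series. A discrepancy of constant size must then be spread over the $m$ gadgets, which costs $\Omega(1/m^2)$, as in Nesterov's lower bound for smooth optimization [Nes04].

Diakonikolas and Kornowski [DK26] recently obtained a parallel speedup for packing linear programs, by different methods.

Throughout, $f(T\mid S)=f(S\cup T)-f(S)$ and $x_+=\max(x,0)$.

## 2. The algorithm

### 2.1 Setup

Let $\delta_0$ be the largest power of two not exceeding $\varepsilon/50$. If $k\le2/\sqrt{\delta_0}$, run greedy. So assume $k>2/\sqrt{\delta_0}\ge20$, and put $\beta=1-1/k$.

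Let $\mu=\max_a f(\{a\})$, which we may assume is positive. Then $\mu\le \mathrm{OPT}\le k\mu$. We try in parallel all $O(\varepsilon^{-1}\log k)$ guesses $v=(1+\varepsilon/2)^j\mu\le k\mu$ with $j\ge0$. Each run is cut off at the round bound proved below, and a final round selects the best output.

One guess satisfies $(1-\varepsilon/2)\mathrm{OPT}\le v\le\mathrm{OPT}$. Fix it and replace $f$ by the monotone submodular function $\min(f/v,1)$. Now $f\le1$, and $f(S^*)=1$ for some $S^*$ with $|S^*|=k$. Write
$$D(S)=1-f(S),\qquad g(a\mid S)=k\,f(\{a\}\mid S).$$
Since $\beta^ke^{21\delta_0}\le\beta^k+\varepsilon/2$, it suffices to find a feasible $S$ with
$$D(S)\le\beta^ke^{21\delta_0}.\tag{1}$$

We store solutions as lists, possibly with repetitions, and $|S|$ denotes the length of the list. For a sequence $a_0,a_1,\dots$ with prefixes $R_j=(a_0,\dots,a_{j-1})$ and any index set $I$, submodularity gives
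$$f(\{a_j:j\in I\}\mid S)\ge\frac1k\sum_{j\in I}g(a_j\mid S\cup R_j).\tag{2}$$

Let $M$ be the least positive integer with $M^{M/2}>ne^{4M}$. Then $M=\Theta(\log n/\log\log n)$ and $M\ln M\ge2\ln n$.

The algorithm runs in stages $\delta=\delta_0,2\delta_0,\dots,1/16$. Within a stage put $\sigma=\sqrt\delta$, so that $\sigma\le1/4$ and $\sigma k\ge2$.

**Definition.** A *move at $S$ with credit $c$* is a list $W$ with $|W|\le\sigma k$ and
$$D(S\cup W)\le\beta^{|W|}D(S)+4\delta|W|/k-c.$$
A number $\Lambda$ is a *cap at $S$* if $f(T\mid S)\le\Lambda|T|/k+\delta$ for all $T\subseteq E$.

**Lemma 5.** If $\Lambda$ is a cap at $S$ and $S'\supseteq S$, then $\Lambda$ is a cap at $S'$, and
$$\frac1k\sum_{a\in S^*}\min\{g(a\mid S'),\Lambda\}\ge D(S')-\delta.$$

*Proof.* The first claim is submodularity. For the second, let $T=\{a\in S^*:g(a\mid S')>\Lambda\}$. Then
$$D(S')=f(S^*\mid S')\le f(T\mid S')+\frac1k\sum_{a\in S^*\setminus T}g(a\mid S'),$$
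and $f(T\mid S')\le\Lambda|T|/k+\delta$. ∎

### 2.2 Finding a cap

**Lemma 6.** Let $\Lambda=D(S)+\sigma$. There is a procedure using at most $M$ rounds and $O(nM)$ queries that reports failure with probability at most $1/2$. Otherwise it either returns a move at $S$ with credit $\sigma^3/16$, or correctly certifies that $\Lambda$ is a cap at $S$.

*Proof.* Suppose first that $\delta k\le16$. Query all $g(a\mid S)$. If all are at most $\Lambda$, then $\Lambda$ is a cap. Otherwise a single element is a move with credit $\sigma/k\ge\sigma^3/16$.

Now suppose $\delta k>16$, and let $s=\lfloor\delta k/8\rfloor\ge\delta k/16$. Start with an empty list $V$ and weights $w_a=1$ for $a\in E$. Repeat the following $M$ times. Each iteration takes one round and $O(n)$ queries.

1. Draw $s$ elements independently, with probabilities proportional to $w$. Let $U$ be $V$ followed by these elements. If $f(U\mid S)\ge\delta/2$, return $U$.
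2. Call a new draw *high* if its marginal $g$, with respect to $S$ and its predecessors in $U$, is at least $\Lambda$. Append the high draws to $V$. If $|V|\ge s$, return $V$.
3. Let $H=\{a:g(a\mid S\cup U)\ge\Lambda\}$. Record $p=w(H)/w(E)$, and multiply $w_a$ by $M$ for every $a\in H$.

At the end, certify the cap if the recorded values satisfy $\sum p\le4$. Otherwise report failure.

*Returned lists are moves.* A returned list $W$ has length less than $2s\le\delta k/4$. Moreover $\beta^{|W|}D(S)\ge D(S)-D(S)|W|/k$. So a list returned in step 1 has credit at least $\delta/4$. In step 2, submodularity gives $f(V\mid S)\ge\Lambda|V|/k$, so the credit is at least $\sigma s/k\ge\sigma^3/16$.

*Failure is unlikely.* There are always fewer than $2s$ high draws in total. For each draw, let $\pi$ be its conditional probability of being high, given the past. Then $\mathbb E\sum\pi\le2s$. In an iteration that reaches step 3, each of the $s$ draws has $\pi\ge p$, by submodularity. Hence $\mathbb E\sum p\le2$, and Markov's inequality bounds the failure probability by $1/2$.

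*Certificates are correct.* If the cap is certified, the final weights satisfy
$$w(E)\le n\prod(1+Mp)\le ne^{4M}.$$
Suppose $\Lambda$ is not a cap. Put $\phi(T)=f(T\mid S)-\Lambda|T|/k$, and take an inclusion-minimal $T$ with $\phi(T)>\delta$. Order $T$ and set $\omega_a=\phi(T_{\le a})-\phi(T_{<a})$. By submodularity and minimality, $\omega_a\ge\phi(T)-\phi(T\setminus\{a\})>0$. Also $\omega(T)=\phi(T)>\delta$. In every iteration,
$$f(T\mid S)\le f(U\mid S)+\sum_{a\in T}f(\{a\}\mid S\cup U\cup T_{<a})\le\frac\delta2+\frac{\Lambda|T|}k+\omega(T\cap H).$$
Indeed, each summand is at most $\Lambda/k+\omega_a$, and is at most $\Lambda/k$ if $a\notin H$.

It follows that $\omega(T\cap H)\ge\omega(T)/2$ in every iteration. So some element lies in $H$ at least $M/2$ times. Its final weight is at least $M^{M/2}>ne^{4M}$, a contradiction. ∎

### 2.3 Moving or learning

We need the Tomić–Weyl inequality for weak majorization, with an error term.

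**Lemma 7.** Let $\eta>0$ and $x_0\ge\dots\ge x_{N-1}$. If $\sum_{j<i}(x_j-\rho_j)\le B$ for all $1\le i\le N$, then
$$\sum_{j<N}\big(e^{\eta x_j}-e^{\eta\rho_j}\big)\le B\eta e^{\eta x_0}.$$

*Proof.* By convexity, the left side is at most $\sum_j\eta e^{\eta x_j}(x_j-\rho_j)$. The coefficients $\eta e^{\eta x_j}$ are positive and nonincreasing, so summation by parts gives the claim. ∎

Set
$$\eta=\frac{\ln M}{4\sigma},\qquad\gamma=\frac{\sigma^3}{4M},\qquad\theta=\frac{\eta\delta}M\le1.$$
For a positive probability distribution $z$ on $E$, let $\Phi(z)=\frac1k\sum_{a\in S^*}\ln z_a\le0$.

**Lemma 8.** Suppose $\Lambda$ is a cap at $S$ and $D(S)\le\Lambda\le D(S)+2\sigma$. Given $z$, there is a one-round procedure with $O(n)$ queries that succeeds with probability at least $\theta/6$ and otherwise reports failure. On success it returns either a move at $S$ with credit $\gamma$, or a positive distribution $z'$ with $\Phi(z')\ge\Phi(z)+\eta\delta$.

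*Proof.* Write $D=D(S)$, $\bar g=\min(g,\Lambda)$ and $N=\lfloor\sigma k\rfloor\ge\sigma k/2$. Define the benchmark
$$\rho_j=\beta^jD-4\delta\qquad(0\le j<N).$$
Since $\rho_j\ge D-j/k-4\delta\ge D-2\sigma$, we have
$$\Lambda-4\sigma\le\rho_j\le\Lambda,\qquad \frac1k\sum_{j<i}\rho_j=(1-\beta^i)D-\frac{4\delta i}k.\tag{3}$$

Draw $a_0,\dots,a_{N-1}$ independently from $z$, and an independent uniform index $J\in\{0,\dots,N-1\}$. In one round, compute all $g_j=g(a_j\mid S\cup R_j)$, as well as $g(a\mid S\cup R_J)$ for all $a\in E$.

Call the sequence *good* if, for some $1\le i\le N$, the $i$ largest values $g_j$ have sum at least $\sum_{j<i}\rho_j+k\gamma$. By (2) and (3), the corresponding elements then form a move with credit $\gamma$, which we return.

Define
$$Z=\sum_az_ae^{\eta\bar g(a\mid S\cup R_J)},\qquad X=e^{-\eta\Lambda}\big(Z-e^{\eta\rho_J}\big)\ge-1.$$
If the sequence is not good and $X\le\theta$, return
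$$z'_a=z_a\,e^{\eta\bar g(a\mid S\cup R_J)}/Z.$$
In the remaining case, report failure.

*The update makes progress.* When $z'$ is returned, the sequence is not good, so
$$f(R_J\mid S)=\frac1k\sum_{j<J}g_j\le(1-\beta^J)D+\gamma.$$
Lemma 5 and $\gamma\le\delta$ then give
$$\frac1k\sum_{a\in S^*}\bar g(a\mid S\cup R_J)\ge\beta^JD-\gamma-\delta\ge\rho_J+2\delta.$$
By (3), $e^{\eta\Lambda}\le Me^{\eta\rho_J}$. So $X\le\theta$ implies $Z\le e^{\eta\rho_J}(1+\eta\delta)$. Therefore
$$\Phi(z')-\Phi(z)\ge\eta(\rho_J+2\delta)-\ln Z\ge\eta\delta.$$

*Success probability.* Let $q$ be the probability of success. Each $a_j$ has law $z$ and is independent of $R_j$, so
$$\mathbb EX=\mathbb E\Big[\frac{e^{-\eta\Lambda}}N\sum_{j<N}\big(e^{\eta\min(g_j,\Lambda)}-e^{\eta\rho_j}\big)\Big].$$
The quantity in brackets is always at most $1$. If the sequence is not good, apply Lemma 7 to the decreasing rearrangement of the numbers $\min(g_j,\Lambda)$, with $B=k\gamma$. The quantity is then at most $\eta k\gamma/N\le\theta/2$. Thus $\mathbb EX\le\theta/2+q$.

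On failure $X>\theta$, and always $X\ge-1$, so $\mathbb EX\ge(1-q)\theta-q$. Combining the two bounds gives $q(2+\theta)\ge\theta/2$, and hence $q\ge\theta/6$. ∎

### 2.4 Proof of Theorem 1

Start with $S$ empty. At the beginning of each stage $\delta$, let $z$ be uniform and let $\Lambda=\infty$. Repeat the following until the credits of the moves made in this stage total at least $41\delta$.

* If $\Lambda>D(S)+2\sigma$, call Lemma 6. Append the returned move to $S$, or set $\Lambda=D(S)+\sigma$ if this cap is certified.
* Otherwise call Lemma 8. Append the returned move to $S$, or replace $z$ by $z'$.

After each move, query the new value $D(S)$. Halt the whole process as soon as $|S|\ge k$. The hypotheses of Lemma 8 hold because caps persist and $D(S)$ never increases.

Each call runs independent copies in parallel and uses a successful one. We use $O(\log n)$ copies for Lemma 6 and $O(\theta^{-1}\log n)$ copies for Lemma 8. The count below shows that there are $O(M/\sqrt{\delta_0})=O(Mk)$ calls, so all succeed with probability at least $1-1/n$.

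**Rounds and queries.** In one stage, the calls are of four kinds.

* Lemma 6 returns $O(\delta/\sigma^3)=O(1/\sigma)$ moves.
* Lemma 6 certifies $O(1/\sigma)$ caps. Each lies in $[0,2]$ and is more than $\sigma$ below the previous one.
* Lemma 8 returns $O(\delta/\gamma)=O(M/\sigma)$ moves.
* Lemma 8 updates $z$ at most $\ln n/(\eta\delta)\le2M/\sigma$ times, since $\Phi$ starts at $-\ln n$ and never exceeds $0$.

So the stage takes $O(M/\sigma)$ rounds. The sum over stages is geometric and equals $O(M/\sqrt\varepsilon)$. Each round makes $O(nM\log n/\sqrt\varepsilon)$ queries per guess, which gives the claimed query bound.

**Value.** Let $\Psi(S)=\beta^{-|S|}D(S)\ge0$. Initially $\Psi\le1$. We always have $|S|\le5k/4$, and $k\ge20$, so $1\le\beta^{-|S|}\le4$. A move $W$ with credit $c$ therefore increases $\Psi$ by at most $16\delta|W|/k-c$.

Consequently $\Psi$ never rises more than $20\delta$ above its value at the start of stage $\delta$, and a completed stage lowers it by at least $21\delta$. The stage $\delta=1/16$ cannot be completed, since $\Psi$ would become negative. So the process halts during some stage $\delta$. The parameters of the earlier stages sum to $\delta-\delta_0$. Throughout the last stage, including after its last move,
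$$\Psi\le1-21(\delta-\delta_0)+20\delta\le e^{21\delta_0-\delta}.$$

Let $W$ be the last move and $S$ the list just before it. Put $\lambda=(k-|S|)/|W|\in(0,1]$. In one more round, compute the successive marginals of $W$ over $S$. Output $S$ together with the $k-|S|$ entries of $W$ whose marginals are largest. By (2),
$$D(\text{output})\le(1-\lambda)D(S)+\lambda D(S\cup W)\le e^{21\delta_0-\delta}\,\beta^k\,\mathbb E[\beta^Y],$$
where $Y$ equals $|S|+|W|-k$ with probability $\lambda$, and $|S|-k$ otherwise. The variable $Y$ has mean zero and range at most $\sigma k$. Hoeffding's lemma gives $\mathbb E[\beta^Y]\le\exp((\sigma k\ln\beta)^2/8)\le e^\delta$. This proves (1), and with it Theorem 1. ∎

## 3. The lower bound

The notation in this section is independent of Section 2.

### 3.1 The hidden structure

Let $L$ be the largest integer with $(L+1)^L\le n^{1/4}$, so $L=\Theta(\log n/\log\log n)$. Put
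$$m=\Big\lfloor\frac1{200\sqrt\varepsilon}\Big\rfloor,\quad r=mL,\quad\zeta=\frac1{\lfloor n^{1/20}\rfloor},\quad\tau=\zeta^3,\quad\kappa=\zeta^{-8},\quad k=m\kappa.$$
Then $1\le m\le n^{1/80}$, so $\zeta m^3\to0$ and $\tau r\to0$ uniformly in $\varepsilon$. We show that $r-1$ rounds do not suffice.

Fix disjoint groups $E_1,\dots,E_m$, each of size $4\zeta^{-2}\kappa(L+1)^L$. Their total size is at most $n$ for large $n$. Our function ignores all other elements, so from now on all sets lie in $\bigcup_jE_j$.

Independently in each group, choose a uniformly random chain
$$E_j=Y_{j,0}\supset Y_{j,1}\supset\dots\supset Y_{j,L}\supset P_j,\qquad |Y_{j,i}|=\frac{|Y_{j,i-1}|}{L+1},\quad|P_j|=\kappa.$$
The planted optimum is $P=\bigcup_jP_j$, which has size $k$.

For $1\le j\le m$ and $1\le i\le L$, define the following modular functions of a set $S$:
$$t=\frac{|S|}k,\qquad t_j=\frac{|S\cap E_j|}\kappa,\qquad y=\frac{|S\cap P|}\kappa,$$
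$$x_{j,i}=\frac{|S\cap(Y_{j,i-1}\setminus Y_{j,i})|}\kappa,\qquad b_{j,i}=\frac{|S\cap Y_{j,i}|}\kappa-\frac{x_{j,i}}L.$$
Thus $b_{j,i}$ measures the bias of $S$ towards $Y_{j,i}$ within $Y_{j,i-1}$. With the conventions $t_0=t_m$ and $b_{0,L}=t$, let
$$u_{j,i}=b_{j,i}-b_{j,i+1}=\Big(1+\frac1L\Big)x_{j,i+1}-\frac{x_{j,i}}L\qquad(1\le i<L),$$
$$d_j=\frac{b_{j-1,L}-b_{j,1}}6,\qquad\ell_j=\frac{t+t_{j-1}+t_j}3,\qquad\ell_j^\pm=\ell_j\pm d_j.$$
On every singleton,
$$|d_j|\le\frac{\ell_j}2\le\frac1{2\kappa},\qquad\text{and hence}\qquad\frac{t_j}6\le\ell_j^\pm\le\frac3{2\kappa}.\tag{4}$$
At $S=P$, all of $t$, $t_j$ and $b_{j,i}$ equal $1$. So $\ell_j^\pm(P)=1$.

### 3.2 Two supermodular functions

Define two penalties that are constant near zero:
$$h(u)=\frac1{100}\int_0^u\min\{1,L(v-\tau)_+\}\,dv,\qquad\psi(d)=\cosh\big((|d|-\tau)_+\big).$$
Let $Q_j=\sum_{i=1}^{L-1}h(u_{j,i})$, which does not depend on $S\cap P$. Set
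$$A_j=e^{Q_j-\ell_j}\psi(d_j),\qquad U_j^\pm=e^{Q_j-\ell_j^\pm},$$
$$B_j(S)=\frac12\sum_\pm U_j^\pm(S\setminus P)\big(1-\ell_j^\pm(S\cap P)\big).$$
Let $A$ and $B$ be the averages of $A_j$ and $B_j$ over $j$. Note that $A(\emptyset)=B(\emptyset)=1$ and $B(P)=0$. Up to small corrections, the algorithm will see $1-A$, while $1-B$ governs sets that contain a noticeable part of $P$.

Let $\mathcal C$ be the class of nonnegative, nonincreasing, supermodular set functions. It is closed under averages. It is also closed under products, because the decrement
$$F(S+a)\,[G(S)-G(S+a)]+G(S)\,[F(S)-F(S+a)]$$
of $FG$ is nonnegative and nonincreasing in $S$.

We also use a standard criterion. Let $\Gamma\ge0$ have a locally Lipschitz gradient on the nonnegative orthant, with nonpositive first partials and almost everywhere nonnegative second partials. Substituting modular functions with nonnegative coefficients into $\Gamma$ gives a member of $\mathcal C$.

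**Lemma 9.** The functions $U_j^\pm$, $A$ and $B$ belong to $\mathcal C$.

*Proof.* Regard $F_j=\exp(Q_j-t_j/6)$ as a function of $x_{j,1},\dots,x_{j,L}$ and $|S\cap Y_{j,L}|/\kappa$. These variables sum to $t_j$. We have $0\le h'\le1/100$ and $0\le h''\le L/100$. So each first partial of $Q_j$ has absolute value at most $1/50$, and each second partial is at least
$$-\frac L{100}\cdot\frac{1+1/L}L\ge-\frac1{50}.$$
The first partials of $F_j$ are therefore negative, and its second partials are at least $F_j\big[(\frac16-\frac1{50})^2-\frac1{50}\big]>0$. Hence $F_j\in\mathcal C$.

By (4), $U_j^\pm=F_j\,e^{-(\ell_j^\pm-t_j/6)}\in\mathcal C$. The function $1-\ell_j^\pm(S\cap P)$ also lies in $\mathcal C$, so $B\in\mathcal C$.

Next,
$$A_j=F_j\cdot e^{-(t+t_{j-1})/6}\cdot\Gamma\Big(\frac{\ell_j}4+\frac{d_j}2,\ \frac{\ell_j}4-\frac{d_j}2\Big),\qquad\Gamma(v,w)=e^{-v-w}\psi(v-w).$$
Both arguments of $\Gamma$ have nonnegative coefficients, by (4). Up to the factor $e^{-v-w}$, the first partials of $\Gamma$ are $-\psi\pm\psi'$. Its second partials are $\psi\pm2\psi'+\psi''$ and $\psi-\psi''$. On $(-\tau,\tau)$ we have $\psi'=\psi''=0$. Outside $[-\tau,\tau]$ we have $|\psi'|\le\psi=\psi''$. So the criterion applies, and $A\in\mathcal C$. ∎

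**Lemma 10.** We have $-2y^2\le B-A\le\tau$. Moreover, for $a\notin S$,
$$(B-A)(S+a)-(B-A)(S)\ge-\frac{2\tau+3\,y(S+a)\,\mathbf 1[a\in P]}\kappa.$$

*Proof.* We compare both functions with $C_j=\frac12(U_j^++U_j^-)=e^{Q_j-\ell_j}\cosh d_j$. The formulas for $A_j$ and $C_j$ make sense for fractional sets. There too $C_j\le1$, because $Q_j\le t_j/50\le\ell_j^\pm$.

The mean value theorem gives
$$0\le\cosh d-\psi(d)\le\tau\cosh d,\qquad|\sinh d-\psi'(d)|\le\tau\cosh d.$$
Hence $0\le C_j-A_j\le\tau$. As an element is added continuously, $Q_j-\ell_j$ changes at rate at most $1.02/\kappa$, and $d_j$ at rate at most $0.5/\kappa$. So $C_j-A_j$ changes by at most $2\tau/\kappa$.

With $\chi(v)=e^{-v}-1+v$, we have
$$(C_j-B_j)(S)=\frac12\sum_\pm U_j^\pm(S\setminus P)\,\chi\big(\ell_j^\pm(S\cap P)\big).$$
For $v\ge0$ we have $0\le\chi(v)\le v^2/2$ and $0\le\chi'(v)\le v$. Also $\ell_j^\pm(S\cap P)\le3y/2$. So $0\le C_j-B_j\le2y^2$. Adding $a\notin P$ does not increase $C_j-B_j$, since $U_j^\pm$ is nonincreasing. Adding $a\in P$ increases it by at most $3y(S+a)/\kappa$.

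Now write $B_j-A_j=(C_j-A_j)-(C_j-B_j)$ and average over $j$. ∎

### 3.3 The hard function

Define
$$B'=B+18\zeta(y-\zeta)+\frac{2\tau|S|}\kappa,\qquad G=\begin{cases}\max(A,B')&\text{if }y\le3\zeta,\\ B'&\text{otherwise,}\end{cases}$$
$$f(S)=\min\Big\{1,\ 1-G(S)+\frac{21\zeta|S|}\kappa\Big\}.$$

**Lemma 11.** The function $f$ is monotone and submodular, with $f(\emptyset)=0$ and $f(P)=1$. If $|S|>\kappa/\zeta$, then $f(S)=1$. If $|S|\le\kappa/\zeta$ and $y(S)\le\zeta/2$, then
$$f(S)=\min\Big\{1,\ 1-A(S)+\frac{21\zeta|S|}\kappa\Big\}.\tag{5}$$

*Proof.* Both $A$ and $B'$ are supermodular. By Lemma 10, $B'-A$ is nondecreasing on the sets with $y\le3\zeta$. When $2\zeta\le y\le3\zeta$, it is at least $-18\zeta^2+18\zeta^2=0$. So $G=B'$ whenever $y\ge2\zeta$.

To prove that $G$ is supermodular, we check for distinct $a,a'\notin S$ that
$$G(S+a)+G(S+a')\le G(S)+G(S+a+a').$$
If $y(S)\ge2\zeta$, then $G=B'$ on all four sets. Otherwise all four sets have $y\le2\zeta+2/\kappa\le3\zeta$, so $G=\max(A,B')$ on them. The inequality is immediate if the same function attains both maxima on the left. In the mixed case, the supermodularity of $A$ and the monotonicity of $B'-A$ give
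$$A(S+a)+B'(S+a')=A(S+a)+A(S+a')+(B'-A)(S+a')\le A(S)+B'(S+a+a').$$
(This argument for the maximum of two functions is classical; see [Lov83].)

Adding an element increases each of $A$ and $B'$ by at most $20\zeta/\kappa$. By the same case distinction, this also holds for $G$. So $1-G+21\zeta|S|/\kappa$ is submodular, vanishes at $\emptyset$, and has all marginals at least $\zeta/\kappa$. Its truncation $f$ is therefore monotone and submodular, and equals $1$ when $|S|>\kappa/\zeta$.

Since $y(P)=m$ and $B(P)=0$, we have $G(P)=B'(P)\le20\zeta m$. Hence $f(P)=1$.

Finally, if $|S|\le\kappa/\zeta$ and $y\le\zeta/2$, then $B'-A\le\tau-9\zeta^2+2\zeta^2<0$. This gives (5). ∎

### 3.4 Each round reveals one level

List the pairs $(j,i)$, $1\le i\le L$, in lexicographic order. Write $Y_1,\dots,Y_r$ and $b_1,\dots,b_r$ for the corresponding sets and biases, and put $b_0=t$. The quantities $6d_j$ and $u_{j,i}$ are exactly the differences $b_{q-1}-b_q$ for $1\le q\le r$.

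Call $S$ *$p$-typical* if either $|S|>\kappa/\zeta$, or
$$y(S)\le\zeta/2\quad\text{and}\quad|b_q(S)|\le\tau/2\ \text{ for all }q\ge p.$$
Define $f_p(S)=1$ when $|S|>\kappa/\zeta$. Otherwise define $f_p(S)$ by (5), with every difference $b_{q-1}-b_q$ with $q>p$ replaced by zero. Then $f_p$ depends only on $Y_1,\dots,Y_p$. Since $h$ and $\psi$ are constant on $[-\tau,\tau]$, Lemma 11 shows that $f=f_p$ on all $p$-typical sets.

**Lemma 12.** A set $S$ determined by $Y_1,\dots,Y_{p-1}$ is $p$-typical except with probability $(2r+1)e^{-1/(8\zeta)}$.

*Proof.* We may assume $|S|\le\kappa/\zeta$. Fix $q\ge p$, corresponding to the pair $(j,i)$, and condition on $Y_1,\dots,Y_{q-1}$. Put $s=|S\cap Y_{j,i-1}|$. Then $|S\cap Y_q|$ is hypergeometric with $s$ draws and mean $s/(L+1)$, and
$$b_q=\frac{1+1/L}\kappa\Big(|S\cap Y_q|-\frac s{L+1}\Big).$$
Hoeffding's inequality for sampling without replacement [Hoe63] gives
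$$\Pr[|b_q|>\tau/2]\le2\exp\Big(-\frac{2(\tau\kappa/4)^2}{\kappa/\zeta}\Big)=2e^{-1/(8\zeta)}.$$

Given all the $Y_q$, the count $|S\cap P|$ is a sum of independent hypergeometric variables. They involve at most $\kappa/\zeta$ draws in total, and their total mean is at most $(\kappa/\zeta)(\zeta^2/4)=\zeta\kappa/4$. Hoeffding's bound on their moment generating functions gives
$$\Pr[y>\zeta/2]\le e^{-\zeta^3\kappa/8}\le e^{-1/(8\zeta)}.$$
A union bound completes the proof. ∎

### 3.5 Proof of Theorem 2

Consider an algorithm with $r-1$ rounds and at most $\exp(n^{1/21})$ queries, and fix its random bits. By monotonicity, we may assume that its output consists of exactly $k$ elements of $\bigcup_jE_j$.

Simulate it with round $p$ answered by $f_p$. The queries of round $p$ are then determined by $Y_1,\dots,Y_{p-1}$, and the output is determined by $Y_1,\dots,Y_{r-1}$. By Lemma 12, every round-$p$ query is $p$-typical and the output is $r$-typical, except with probability
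$$\big(e^{n^{1/21}}+1\big)(2r+1)e^{-1/(8\zeta)}\le e^{-n^{1/21}}.$$
Outside this exceptional event, the simulation coincides with the real execution on $f$.

It remains to bound $f(S)$ for an $r$-typical set of size $k$. For such a set $t=1$ and $|b_r|\le\tau/2$, and (5) applies. The average of the $\ell_j$ is $t=1$, so the inequality of arithmetic and geometric means gives
$$\ln A(S)\ge-1+\frac1m\sum_j\ln\psi(d_j)+\frac1m\sum_{j,i}h(u_{j,i}).\tag{6}$$
Both $\ln\psi$ and $h$ are nonnegative and convex, and are nondecreasing on $[0,\infty)$. The differences telescope:
$$6\sum_jd_j+\sum_{j,i}u_{j,i}=b_0-b_r\ge\frac34.$$
So one of the following two cases holds.

* **Case 1: $\sum_jd_j\ge1/24$.** By Jensen's inequality, and since $\ln\cosh v\ge v^2/3$ on $[0,1]$,
$$\frac1m\sum_j\ln\psi(d_j)\ge\ln\psi\Big(\frac1{24m}\Big)\ge\ln\cosh\frac1{48m}\ge\frac1{6912\,m^2}.$$

* **Case 2: $\sum_{j,i}u_{j,i}\ge1/2$.** Add $m$ zero terms, so that there are $r$ terms in all. By Jensen's inequality,
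$$\frac1m\sum_{j,i}h(u_{j,i})\ge L\,h\Big(\frac1{2r}\Big)=\frac{L^2}{200}\Big(\frac1{2r}-\tau\Big)^2\ge\frac1{3200\,m^2}.$$

In both cases, (5) and (6) give, for large $n$,
$$f(S)\le1-\frac1e-\frac1{6912\,e\,m^2}+21\zeta m\le1-\frac1e-\frac1{20000\,m^2}\le1-\frac1e-2\varepsilon.$$
Here we used $\zeta m^3\to0$ and $m^2\le1/(40000\varepsilon)$. Since $\mathrm{OPT}=f(P)=1$ and $r-1=\Omega\big(\frac{\log n}{\sqrt\varepsilon\,\log\log n}\big)$, averaging over the random bits proves Theorem 2. ∎

## 4. Remarks

We have not optimized the exponent $1/40$. Some polynomial lower limit on $\varepsilon$ is necessary in Corollary 3, because Corollary 4 achieves $\varepsilon=0$ in $\tilde O(\sqrt n)$ rounds. Two questions remain open: whether $\tilde\Theta(\sqrt k)$ rounds is tight for the exact ratio $1-1/e$, and whether the rate $\varepsilon^{-1/2}$ is achievable under a matroid constraint.
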